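\documentclass[a4paper,reqno,oneside,11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title[The support of fourth order gradient flows]{On the propagation and the asymptotic shape of the support for fourth order equations of gradient flow type}
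\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wasserstein gradient flow in $\R^d$ of the energy $\int|\nabla\rho^\alpha|^2$, which is the Quantum-Drift-Diffusion equation for $\alpha=1/2$ and a thin-film equation for $\alpha=1$. For every $\alpha>1/2$ and every $d\geq1$, we prove that all finite energy limits of the minimizing movement scheme have finite speed of propagation, and we give a pointwise criterion for waiting times. For compactly supported data of arbitrary size and shape, we then show that the Hausdorff distance between the support and the expanding Barenblatt ball tends to zero, without rescaling, and we find the optimal rate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results and state of the art}
Let $d\geq 1$ and $\alpha>1/2$. We study in $(0,\infty)\times\R^d$ the Cauchy problem
\begin{equation}\label{eq:main}
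\partial_t\rho+\frac1\alpha\dv\left(\rho\nabla\left(\rho^{\alpha-1}\Delta\rho^\alpha\right)\right)=0,\qquad \rho|_{t=0}=\rho_0\geq0.
\end{equation}
This family, introduced by Denzler and McCann \cite{DM}, consists of the Wasserstein gradient flows of the \emph{generalized Fisher informations}, or \emph{Korteweg energies},
\[
\cE(\rho)=\frac1{2\alpha^2}\int|\nabla\rho^\alpha|^2\,dx.
\]
We take $\rho_0$ in the set $\cX$ of probability densities with finite second moment and $\rho^\alpha\in H^1(\R^d)$. A \emph{gradient flow solution} is any limit of the minimizing movement scheme, see Definition \ref{def:sol}. Such solutions exist for all $\rho_0\in\cX$ and satisfy \eqref{eq:main} weakly. For $\alpha\leq1$ they are the solutions of Matthes, McCann and Savar\'e \cite{MMS}.

Throughout the paper we set
\[
m=\alpha+\frac12,\qquad \kappa=1+d(m-1),\qquad \beta=\frac1{4+2d(m-1)},\qquad \omega=\frac{m}{2(m-1)}.
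\]
Equation \eqref{eq:main} has the self-similar Barenblatt solution $R(t)^{-d}U(P_*(x/R(t)))$, where
\begin{equation}\label{eq:baren}
U(P)=\big((m-1)P_+\big)^{\frac1{m-1}},\qquad P_*(y)=\frac{r_*^2-|y|^2}{2},\qquad R(t)=\Big(1+\frac{\kappa t}{\beta}\Big)^\beta,
\end{equation}
and $r_*>0$ is fixed by $\int U(P_*)=1$. Its support is the ball of radius $r_*R(t)$. There is no comparison principle, so this solution cannot serve as a barrier. Our first result shows that, up to a constant, no solution spreads faster.

\begin{thm}\label{teo:fsp}
Let $\alpha>1/2$. There are $\e_0,c,C>0$, depending only on $d$ and $\alpha$, such that every gradient flow solution of \eqref{eq:main} with $\rho_0\in\cX$ has the following properties.
\begin{enumerate}
\item Let $x_0\in\R^d$ and $T>0$ be such that
\begin{equation}\label{eq:crit}
r^{-d}\int_{B_r(x_0)}\rho_0^m\,dx\leq\e_0\Big(\frac{r^4}{T}\Big)^{\omega}\quad\mbox{for all }r>0.
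\end{equation}
Then, for all $t\in[0,T]$, $\rho(t)$ satisfies \eqref{eq:crit} with $C$ in place of $\e_0$.
\item For all $t\geq0$, $\supp\rho(t)\subset\{x:\dist(x,\supp\rho_0)\leq Ct^\beta\}$.
\item If $E\subset\R^d$ is closed and $\rho_0\leq A\dist(\cdot,E)^{4/(2\alpha-1)}$, then $\rho(t)=0$ a.e. on $E$ for all $t\leq cA^{1-2\alpha}$.
\end{enumerate}
\end{thm}

The second result determines the support for large times. We write $\dist_H$ for the Hausdorff distance.

\begin{thm}\label{teo:shape}
Let $\alpha>1/2$, let $\rho_0\in\cX$ have compact support and centre of mass $x_c$, and set
\[
\nu=2+\frac2\kappa\quad\mbox{if }d\geq2,\qquad \nu=\frac1\beta\quad\mbox{if }d=1.
\]
For every gradient flow solution of \eqref{eq:main} there is $C>0$ such that
\begin{equation}\label{eq:shape}
\dist_H\left(\supp\rho(t),\overline{B}_{r_*R(t)}(x_c)\right)\leq C\,R(t)^{1-\nu}\quad\mbox{for all }t\geq0.
\end{equation}
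The exponent $\nu$ is optimal for every $\alpha$ and $d$.
\end{thm}

Since $\nu>2$, the distance in \eqref{eq:shape} tends to zero while the ball expands. For $\alpha=1$ the rate is $t^{-4/5}$ on the line and $t^{-1/3}$ in the plane. The initial support may be disconnected or irregular. We make no claim about the smoothness of the free boundary.

For $\alpha=1/2$, \eqref{eq:main} is the Quantum-Drift-Diffusion equation. Its gradient flow theory is due to Gianazza, Savar\'e and Toscani \cite{GST}, and Fischer \cite{F} proved that it has infinite speed of propagation. Thus the assumption $\alpha>1/2$ cannot be relaxed to $\alpha\geq1/2$.

For $\alpha=1$, \eqref{eq:main} is the thin-film equation with linear mobility. Finite speed of propagation for entropy solutions was proved by Bernis \cite{B1} for $d=1$ and by Bertsch, Dal Passo, Garcke and Gr\"un \cite{BDGG} for $d=2,3$. Waiting times were obtained in \cite{DGG,GG}, and in \cite{FM} for a Lagrangian discretization. The known bounds give the size of the support up to a multiplicative constant. Convergence of the density to the self-similar solution was shown in \cite{CT2,MMS}. Finer asymptotics, which control the free boundary, were obtained by Gnann \cite{G}, Seis \cite{S}, and Seis and Winkler \cite{SW} for small regular perturbations of that solution.

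For the other exponents, the literature concerns existence and convergence of the density. The range $1/2\leq\alpha\leq1$ is treated in \cite{MMS}, and the spectrum of the linearization was computed by McCann and Seis \cite{MS}. Georgiadis and Spirito \cite{GS} constructed weak solutions on the one-dimensional torus with no upper bound on $\alpha$. To our knowledge, for $\alpha>1/2$, $\alpha\neq1$, it was open whether compactly supported data give compactly supported solutions, apart from the explicit ones of \cite{DM}. We also know of no published estimate like \eqref{eq:shape} for general data when $\alpha=1$.

\subsection{Strategy of the proof}
We work with the entropy $\int\rho^m$, whose dissipation is a sum of squares for all $\alpha>1/2$. This structure appears in \cite{CT2,MMS}, and it is what removes the upper bound on $\alpha$ in \cite{GS}. To control the support we need a localized entropy $\int a(x)\rho^m$. The flow interchange lemma of \cite{MMS} requires displacement semiconvexity, which is not available for this functional. We therefore carry out the interchange directly. It leaves a remainder of first order in the time step, made of one term for the forward optimal map and one for the backward map. The two terms cancel in the limit. Theorem \ref{teo:fsp} then follows from an iteration on balls, a pointwise variant of the energy method of \cite{B1,DGG}.

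Theorem \ref{teo:fsp} also turns smallness of a relative entropy into a bound on the support, but it loses a large power. The relative entropy with respect to the Barenblatt profile does not decay fast enough to yield \eqref{eq:shape}. We replace that profile by $U(P)$, where $P$ is the polynomial of degree $N$ for which all moments of $U(P)$ up to order $N$ agree with those of the rescaled solution. This is an entropy moment closure \cite{L}, and it extends the best matching of Dolbeault and Toscani \cite{DT} to higher moments. We prove that the constant in the corresponding entropy-entropy production inequality tends to infinity with $N$; see \cite{BBDE} for inequalities of this kind for the heat equation. Hence the relative entropy decays faster than any given power when $N$ is large, and the loss becomes harmless. The support then follows $\{P>0\}$, and $P$ solves, up to a negligible error, an ordinary differential equation governed by the spectrum of \cite{MS}.

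\subsection*{Notation}
$W_2$ is the quadratic Wasserstein distance, $B_r=B_r(0)$, and $\cP_N$ is the space of polynomials of degree at most $N$. With a density $\rho$ we associate
\[
p=\frac{\rho^{m-1}}{m-1},\quad \mu=\frac{\rho^m}{m},\quad F(\rho)=\frac{\rho^m}{m(m-1)},\quad g=\frac{\nabla\rho^\alpha}{\alpha},\quad z=\rho^{\frac{3m-2}{4}}.
\]
Thus $F'=p$, $\nabla\mu=\rho\nabla p$, $g=\sqrt\rho\,\nabla p$, and $\rho^m=z^q$ with $q=\frac{4m}{3m-2}\in(\frac43,4)$. For $\rho\in\cX$, the product $\sqrt\rho\,\nabla p$ always means $g$. For a function $\psi$ we set $\A\psi=\nabla^2\psi+(m-1)\Delta\psi\,\mathrm{Id}$, so that $\dv\A\psi=m\nabla\Delta\psi$. Differential inequalities in time hold in the sense of distributions.

\subsection*{Organization of the paper}
Section \ref{sec:apriori} contains the formal estimates and the notion of solution, and Section \ref{sec:prel} two preliminary lemmas. In Section \ref{sec:scheme} we derive the entropy inequalities from the discrete scheme. Theorems \ref{teo:fsp} and \ref{teo:shape} are proved in Sections \ref{sec:fsp} and \ref{sec:shape}. The Appendix contains a weighted transport inequality.

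\section{A priori estimates and gradient flow solutions}\label{sec:apriori}

\subsection{Energy estimate}
For smooth positive densities, $\cE=\frac12\int\rho|\nabla p|^2$ has first variation $-\cB(p)$, where
\[
\cB(p)=(m-1)p\Delta p+\tfrac12|\nabla p|^2,\qquad \nabla\cB(p)=\A p\,\nabla p+(m-1)p\nabla\Delta p.
\]
Hence \eqref{eq:main} reads $\partial_t\rho+\dv(\rho\nabla\cB(p))=0$, and $\cE$ decreases at the rate $\int\rho|\nabla\cB(p)|^2$. Since $m\mu=(m-1)\rho p$, we have the generalized Bohm identity (see \cite{BCNV} and \cite[Proposition 3.1]{GS})
\begin{equation}\label{eq:bohm}
\rho\nabla\cB(p)=\dv(\mu\,\A p).
\end{equation}
Consequently, for a test function $\psi$, the time derivative of $\int\rho\psi$ equals
\begin{equation}\label{eq:K}
-\int\mu\,\A p:\nabla^2\psi=\int\big(g\cdot\A\psi\,g+\rho^\alpha g\cdot\nabla\Delta\psi\big)=:\cK(\rho;\psi).
\end{equation}
The quantity $\cK(\rho;\psi)$ is well defined for all $\rho\in\cX$.

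\subsection{Entropy estimate}
A \emph{weight} is a smooth positive function $a$ which is constant outside a compact set. Formally,
\begin{equation}\label{eq:Da}
\frac{d}{dt}\int aF(\rho)=-\cD_a(\rho),\qquad \cD_a(\rho):=\int\mu\,\A p:\nabla^2(ap).
\end{equation}
The bilinear form $\A f:\nabla^2\psi$ is symmetric and non-negative. Evaluating it at $p-\psi$ gives
\begin{equation}\label{eq:dual}
-\cD_1(\rho)\leq2\cK(\rho;\psi)+\int\mu\,\A\psi:\nabla^2\psi.
\end{equation}

\subsection{Definition of gradient flow solutions}
Following \cite{JKO}, for $\tau>0$ we set $\rho^0=\rho_0$ and choose recursively
\begin{equation}\label{eq:jko}
\rho^n\in\operatorname*{argmin}_{\sigma\in\cX}\Big\{\cE(\sigma)+\frac1{2\tau}W_2^2(\sigma,\rho^{n-1})\Big\}.
\end{equation}
Minimizers exist by Lemma \ref{lem:comp}(1) below. We put $\rho_\tau(t)=\rho^n$ for $t\in((n-1)\tau,n\tau]$. Comparing $\rho^n$ with $\rho^{n-1}$ yields
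\begin{equation}\label{eq:basic}
\cE(\rho^n)\leq\cE(\rho_0),\qquad \sum_{n\geq1}W_2^2(\rho^n,\rho^{n-1})\leq2\tau\,\cE(\rho_0).
\end{equation}

\begin{definition}\label{def:sol}
A curve $\rho$ is a \emph{gradient flow solution} of \eqref{eq:main} if, for some sequence $\tau\to0$ and some choice of minimizers in \eqref{eq:jko}, $\rho_\tau(t)\to\rho(t)$ narrowly for every $t\geq0$.
\end{definition}

By \eqref{eq:basic} and the Ascoli--Arzel\`a theorem \cite[Proposition 3.3.1]{AGS}, gradient flow solutions exist and are H\"older continuous with respect to $W_2$.

\section{Some preliminary lemmas on the entropy dissipation}\label{sec:prel}

The first lemma is a weighted, multidimensional form of \cite[Lemma A.1]{GS}. The integration by parts in its proof goes back to Bernis \cite{B2}. We write $[a]=|\nabla a|^4/a^3+|\nabla^2a|^2/a$.

\begin{lemma}\label{lem:coer}
There are $c,C>0$, depending only on $d$ and $m$, such that for all smooth positive functions $\rho$ and $a$ on a flat torus
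\[
\cD_a(\rho)\geq c\int a\big(|\nabla z|^4+|\nabla^2z^2|^2\big)-C\int[a]z^4.
\]
\end{lemma}

\begin{proof}
Let $X=\mu|\nabla^2p|^2$ and $Z=\mu|\nabla p|^4/p^2$. The function $z^4$ is a constant multiple of $\mu p^2$, so $|\nabla z|^4+|\nabla^2z^2|^2\leq C(X+Z)$. Moreover $\mu/p$ is a multiple of $p^{1/(m-1)}$. Integrating the divergence of $a\mu p^{-1}|\nabla p|^2\nabla p$, we get
\[
\frac1{m-1}\int aZ\leq C\int(aX)^{\frac12}(aZ)^{\frac12}+C\int(aZ)^{\frac34}([a]z^4)^{\frac14},
\]
and therefore $\int aZ\leq C\int aX+C\int[a]z^4$. On the other hand, expanding $\nabla^2(ap)$ gives
\[
\cD_a(\rho)\geq\int aX-C\int(aX)^{\frac12}\Big((aZ)^{\frac14}([a]z^4)^{\frac14}+([a]z^4)^{\frac12}\Big).
\]
Young's inequality concludes the proof.
\end{proof}

In the next lemma, either $Q_j=\R^d$ for all $j$, or the $Q_j$ are cubes increasing to $\R^d$. Functions on $Q_j$, including $g_j$, are extended by zero.

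\begin{lemma}\label{lem:comp}
Let $\sigma_j$ be probability densities on $Q_j$ such that their second moments and $\|g_j\|_{L^2(Q_j)}$ are bounded.
\begin{enumerate}
\item Along a subsequence, $\sigma_j\to\sigma\in\cX$ in $L^1\cap L^{2\alpha}$, and $g_j\rightharpoonup g$ in $L^2$.
\item If moreover $\nabla z_j$ is bounded in $L^4(Q_j)$ and $\nabla^2z_j^2$ in $L^2(Q_j)$, then $z_j\to z$ in $L^4_{\rm loc}$ and $g_j\to g$ in $L^2_{\rm loc}$.
\end{enumerate}
Assertion (2) also holds on $[0,T]\times\R^d$, with space-time norms, if the first two bounds are uniform in $t$ and $\sigma_j(t)\to\sigma(t)$ narrowly for every $t$.
\end{lemma}

\begin{proof}
By the Gagliardo--Nirenberg inequality and the unit mass, $\sigma_j^\alpha$ is bounded in $H^1(Q_j)$, hence in $L^r$ for some $r>2$. Then (1) follows from Rellich's theorem, tightness and interpolation.

Since $1<m<2\alpha$, we have $z_j\to z$ in $L^q$. On a cube $K$ we use the inequality
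\begin{equation}\label{eq:ehr}
\|v\|_{L^4(K)}\leq\e\|\nabla v\|_{L^4(K)}+C_{\e,K}\|v\|_{L^q(K)}
\end{equation}
to get $z_j\to z$ in $L^4(K)$. By interpolation $\nabla z_j^2\to\nabla z^2$ in $L^2(K)$, so $\nabla z_j\to\nabla z$ in measure on $K\cap\{z>0\}$. As $g$ is a multiple of $z^{q/4}\nabla z$,
\[
\|g_j-g\|_{L^2(K)}\leq C\|z_j^{q/4}-z^{q/4}\|_{L^4}\|\nabla z_j\|_{L^4(K)}+C\|z^{q/4}(\nabla z_j-\nabla z)\|_{L^2(K)}.
\]
The first term tends to zero, and so does the second by Vitali's theorem. In the time-dependent case, $z_j\to z$ in $L^4(0,T;L^q)$ by dominated convergence, and the same argument applies.
\end{proof}

\section{The approximating scheme}\label{sec:scheme}

The next theorem collects everything that we shall use about gradient flow solutions.

\begin{thm}\label{teo:scheme}
Let $\rho$ be a gradient flow solution with $\rho_0\in\cX$, and let $0\leq t_0<t_1$.
\begin{enumerate}
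\item $\rho\in C([0,\infty);L^1\cap L^{2\alpha})$, $\cE(\rho(t))\leq\cE(\rho_0)$, and $z\in L^4(0,t_1;W^{1,4}(\R^d))$.
\item For all $\psi\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:weak}
\int\psi\rho(t_1)-\int\psi\rho(t_0)=\int_{t_0}^{t_1}\cK(\rho;\psi)\,dt.
\end{equation}
\item There are $c,C>0$, depending only on $d$ and $m$, such that
\begin{equation}\label{eq:local}
\int\phi^4\rho^m(t_1)+c\int_{t_0}^{t_1}\!\!\int\phi^4|\nabla z|^4\leq\int\phi^4\rho^m(t_0)+C\int_{t_0}^{t_1}\!\!\int z^4\big(|\nabla\phi|^4+|\nabla^2\phi|^2\big)
\end{equation}
for $\phi\equiv1$ and for all $\phi\in C_c^\infty(\R^d;[0,1])$.
\item For all compactly supported $\psi\in C([t_0,t_1];C^3(\R^d))$,
\begin{equation}\label{eq:sharp}
\int F(\rho(t_1))-\int F(\rho(t_0))\leq\int_{t_0}^{t_1}\Big(2\cK(\rho;\psi)+\int\mu\,\A\psi:\nabla^2\psi\Big)dt.
\end{equation}
\end{enumerate}
\end{thm}

\begin{proof}
In the first two steps we fix a weight $a$ and one step of the scheme. We write $\rho=\rho^n$ and $\tilde\rho=\rho^{n-1}$, and we denote by $\Phi$ the functional in \eqref{eq:jko}. Let $\bt$ be the optimal map from $\rho$ to $\tilde\rho$, and $\tilde\bt$ its inverse.

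\medskip
\noindent\emph{Step 1: Smooth competitors.}

Cut off and mollify $\rho^\alpha$, add a small constant, and normalize the mass. This gives cubes $Q_j\uparrow\R^d$ and smooth positive probability densities $\sigma_j^0$ on $\overline{Q}_j$, constant near $\partial Q_j$, such that
\[
\sigma^0_j\to\rho\ \mbox{ in }W_2\mbox{ and in }L^m,\qquad \cE_j(\sigma_j^0)\to\cE(\rho).
\]
Here $\cE_j$ is the energy on $Q_j$. We may assume that $a$ is constant near $\partial Q_j$. Let $\sigma_j(s)$ solve
\[
\partial_s\sigma=\dv(\sigma\nabla(ap))\quad\mbox{in }Q_j,\qquad \sigma(0)=\sigma_j^0,
\]
with no-flux boundary conditions. By even reflection this is a problem on a torus. The function $\pi=ap$ solves
\[
\partial_s\pi=(m-1)\pi\Delta\pi+|\nabla\pi|^2-\pi\nabla\ln a\cdot\nabla\pi,
\]
so it stays between its initial extrema. The equation is therefore uniformly parabolic, and the solution is global, smooth and positive \cite[Chapter V]{LSU}.

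Set $\Phi_j(s)=\cE_j(\sigma_j(s))+\frac1{2\tau}W_2^2(\sigma_j(s),\tilde\rho)$. By \eqref{eq:bohm} and the formula for the derivative of $W_2^2$ \cite[Theorem 8.4.7]{AGS},
\begin{equation}\label{eq:dPhi}
\Phi_j'(s)=-\cD_a(\sigma_j(s))+\frac1\tau\int\sigma_j(s)\nabla(ap_j(s))\cdot(\bt_{j,s}-x),
\end{equation}
where $\bt_{j,s}$ is the optimal map from $\sigma_j(s)$ to $\tilde\rho$, and the integrals are over $Q_j$. The right-hand side is continuous in $s$ by the stability of optimal plans.

We have $\Phi_j(0)\to\Phi(\rho)$. Lemma \ref{lem:comp}(1) and the minimality of $\rho$ give $\liminf_j\inf_s\Phi_j(s)\geq\Phi(\rho)$. Hence we can choose $\eta_j\downarrow0$ with $\Phi_j(0)-\inf_s\Phi_j(s)<\eta_j^2$. Let $s_j$ be the first time at which $\Phi_j'\geq-\eta_j$. Then $s_j\leq\eta_j$ and $\Phi_j(s_j)\leq\Phi_j(0)$. From now on $\sigma_j=\sigma_j(s_j)$ and $\bt_j=\bt_{j,s_j}$. Along the auxiliary flow $\frac{d}{ds}\int aF(\sigma)=-\int\sigma|\nabla(ap)|^2$, so
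\[
W_2^2(\sigma_j,\sigma_j^0)\leq s_j\int aF(\sigma_j^0)\to0.
\]
Thus $\sigma_j\to\rho$ in $W_2$ and, the energies being bounded, in the sense of Lemma \ref{lem:comp}(1).

\medskip
\noindent\emph{Step 2: Discrete entropy estimates.}

The $L^2$ norm of $\xi_j=\sqrt{\sigma_j}(\bt_j-x)$ converges to $W_2(\rho,\tilde\rho)$, which is the norm of $\sqrt\rho(\bt-x)$. By the stability of optimal plans, every weak limit of $\xi_j$ equals $\sqrt\rho(\bt-x)$ on $\{\rho>0\}$. These two facts imply that $\xi_j\to\sqrt\rho(\bt-x)$ strongly in $L^2$. Since $\sqrt{\sigma_j}\nabla(ap_j)=ag_j+\sigma_j^\alpha\nabla a/(m-1)$ converges weakly in $L^2$, \eqref{eq:dPhi} and Lemma \ref{lem:tangent} give
\begin{equation}\label{eq:limsup}
\tau\limsup_j\cD_a(\sigma_j)\leq\int\rho\nabla(ap)\cdot(\bt-x)\leq\int aF(\tilde\rho)-\int aF(\rho)+\cR^n,
\end{equation}
where
\begin{equation}\label{eq:rem}
\cR^n=\int F(\rho)\nabla a\cdot(\bt-x)-\int F(\tilde\rho)\big(a-a\circ\tilde\bt\big).
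\end{equation}
Lemma \ref{lem:coer} applies to $\sigma_j$ after reflection. As $[a]$ has compact support and $\inf a>0$, \eqref{eq:ehr} and \eqref{eq:limsup} show that the assumptions of Lemma \ref{lem:comp}(2) hold. By lower semicontinuity,
\begin{equation}\label{eq:disc1}
\int aF(\rho)+c\tau\int a\big(|\nabla z|^4+|\nabla^2z^2|^2\big)\leq\int aF(\tilde\rho)+C\tau\int[a]z^4+\cR^n.
\end{equation}
For $a\equiv1$ we have $\cR^n=0$. Using \eqref{eq:dual} for $\sigma_j$ and the strong local convergence of $g_j$, we also get, for all $\psi\in C_c^3(\R^d)$,
\begin{equation}\label{eq:disc2}
\int F(\rho)-\int F(\tilde\rho)\leq\tau\Big(2\cK(\rho;\psi)+\int\mu\,\A\psi:\nabla^2\psi\Big).
\end{equation}

\medskip
\noindent\emph{Step 3: Compactness and weak formulation.}

From now on $\rho$ denotes the gradient flow solution. By \eqref{eq:basic} and Lemma \ref{lem:comp}(1), $\rho_\tau(t)\to\rho(t)$ in $L^1\cap L^{2\alpha}$ for every $t$, and $\rho$ is continuous in this space. Summing \eqref{eq:disc1} with $a\equiv1$, we bound $\nabla z_\tau$ in $L^4_{t,x}$ and $\nabla^2z_\tau^2$ in $L^2_{t,x}$. With the Gagliardo--Nirenberg inequality, this proves (1). By Lemma \ref{lem:comp}, $z_\tau\to z$ in $L^4_{\rm loc}$ and $g_\tau\to g$ in $L^2_{\rm loc}$ on $[0,\infty)\times\R^d$. Now (4) follows from \eqref{eq:disc2}: we apply it to $\psi(t)$, average over $t\in((n-1)\tau,n\tau]$, and sum over $n$.

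Let $\mathbf{x}_\e$ be the flow of $\nabla\psi$ and $J_\e=\det D\mathbf{x}_\e$. The energy of $(\mathbf{x}_\e)_\#\rho^n$ is
\[
\frac1{2\alpha^2}\int\big|(D\mathbf{x}_\e)^{-T}\nabla\big((\rho^n)^\alpha J_\e^{-\alpha}\big)\big|^2J_\e\,dx,
\]
whose derivative at $\e=0$ is $-\cK(\rho^n;\psi)$. As in \cite{JKO}, minimality gives $\int\rho^n(x-\bt)\cdot\nabla\psi=\tau\cK(\rho^n;\psi)$. Hence
\[
\Big|\int\psi(\rho^n-\rho^{n-1})-\tau\cK(\rho^n;\psi)\Big|\leq\|\nabla^2\psi\|_{L^\infty}W_2^2(\rho^n,\rho^{n-1}).
\]
Summing and using \eqref{eq:basic}, we obtain (2).

\medskip
\noindent\emph{Step 4: The remainder vanishes.}

For $t\in((n-1)\tau,n\tau]$ define, with the maps of the $n$-th step,
\[
\tilde\rho_\tau=\rho^{n-1},\qquad f_\tau=\frac{\nabla a\cdot(\bt-x)}{\tau},\qquad \tilde f_\tau=\frac{a-a\circ\tilde\bt}{\tau}.
\]
By \eqref{eq:basic}, $\sqrt{\rho_\tau}f_\tau$ and $\sqrt{\tilde\rho_\tau}\tilde f_\tau$ are bounded in $L^2_{t,x}$. Let $\xi$ and $\tilde\xi$ be their weak limits along a subsequence. For $\chi\in C_c^\infty(\R^d)$,
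\[
\int\chi\big(\rho_\tau f_\tau-\tilde\rho_\tau\tilde f_\tau\big)=\frac1\tau\int\rho^n\Big(\chi\,\nabla a\cdot(\bt-x)-\chi(\bt)\big(a(\bt)-a\big)\Big)=O\Big(\frac{W_2^2(\rho^n,\rho^{n-1})}{\tau}\Big).
\]
The right-hand side is $O(\tau)$ in $L^1(0,\infty)$. Both $\rho_\tau$ and $\tilde\rho_\tau$ converge to $\rho$ in $L^1_{t,x}\cap L^{2\alpha}_{t,x}$ on bounded time intervals, so $\sqrt\rho\,(\xi-\tilde\xi)=0$. Since $\rho^m=\rho^\alpha\sqrt\rho$, we deduce
\[
\sum_{n=\lceil t_0/\tau\rceil+1}^{\lceil t_1/\tau\rceil}\cR^n\longrightarrow\frac1{m(m-1)}\int_{t_0}^{t_1}\!\!\int\rho^\alpha(\xi-\tilde\xi)=0.
\]
Finally, we take $a=\phi^4+\e$, for which $[a]\leq C(|\nabla\phi|^4+|\nabla^2\phi|^2)$ uniformly in $\e$. We sum \eqref{eq:disc1}, let $\tau\to0$, and then let $\e\to0$. This proves (3).
\end{proof}

\section{Proof of the finite speed of propagation}\label{sec:fsp}

\begin{proof}[Proof of Theorem \ref{teo:fsp}]
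To prove (1), set $n(r)=r^d(r^4/T)^\omega$ and
\[
X(r)=\frac1{n(r)}\int_{B_r(x_0)}\rho_0^m,\qquad Y(r)=\frac1{r^4n(r)}\int_0^T\!\!\int_{B_r(x_0)}z^4.
\]
Let $\phi$ be a standard cut-off function for $B_{r/2}(x_0)\subset B_r(x_0)$, and let $v=\phi^3z$. Since $3q\geq4$, \eqref{eq:local} gives
\begin{equation}\label{eq:cacc}
\sup_{t\leq T}\int v^q+\int_0^T\!\!\int|\nabla v|^4\leq Cn(r)\big(X(r)+Y(r)\big).
\end{equation}
We have $4/q=1+1/\omega$, so the Gagliardo--Nirenberg inequality reads $\|v\|_{L^4}\leq C\|\nabla v\|_{L^4}^b\|v\|_{L^q}^{1-b}$ with $b=d/(d+4\omega)$. With $\vartheta=4/(d+4\omega)$, H\"older's inequality in time yields
\[
\int_0^T\!\!\int v^4\leq CT^{\vartheta\omega}\Big(n(r)\big(X(r)+Y(r)\big)\Big)^{1+\vartheta}.
\]
As $T^{\vartheta\omega}n(r)^\vartheta=r^4$, this implies
\[
Y(r/2)\leq C_0\big(X(r)+Y(r)\big)^{1+\vartheta}.
\]
Choose $\e_0$ with $C_0(2\e_0)^{1+\vartheta}\leq\e_0$. By assumption $X\leq\e_0$, and by Theorem \ref{teo:scheme}(1) $Y(r)\leq\e_0$ for all large $r$. By induction $Y(r)\leq\e_0$ for all $r>0$, and (1) follows from \eqref{eq:cacc}.

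In particular, by Lebesgue's differentiation theorem, for $t\leq T$ the density $\rho(t)$ vanishes at almost every point $x_0$ satisfying \eqref{eq:crit}. This argument uses only \eqref{eq:local} and $z\in L^4_{t,x}$, so it may be started from any time.

Under the assumption of (3), the left-hand side of \eqref{eq:crit} is at most $CA^mr^{4\omega}$ for all $x_0\in E$. Since $m/\omega=2\alpha-1$, (3) follows.

For (2), let $S(t)=\int\rho^m(t)$. The density $\rho(t_0)$ satisfies \eqref{eq:crit} at every point whose distance from $\supp\rho(t_0)$ is at least
\begin{equation}\label{eq:step}
\big(T^\omega S(t_0)/\e_0\big)^{\frac1{d+4\omega}}.
\end{equation}
Hence the support advances by at most this amount during $[t_0,t_0+T]$. The Gagliardo--Nirenberg inequality and the unit mass give $\int|\nabla z|^4\geq cS^{3+4/(d(m-1))}$. Thus \eqref{eq:local} with $\phi\equiv1$ implies $S(t)\leq Ct^{-d(m-1)\beta}$. Since $\omega-d(m-1)\beta=\beta(d+4\omega)$, the quantity \eqref{eq:step} with $T=t_0$ is at most $Ct_0^\beta$. We sum over $t_0=2^{-j}t$, $1\leq j\leq k$. The contribution of the remaining interval $[0,2^{-k}t]$ tends to zero as $k\to\infty$, by \eqref{eq:step} with $t_0=0$.
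\end{proof}

\section{Proof of the convergence of the support}\label{sec:shape}

Let $\rho$ be as in Theorem \ref{teo:shape}, with $x_c=0$. We use the self-similar variables
\[
\rho(t,x)=R(t)^{-d}u(s,y),\qquad y=x/R(t),\qquad s=\ln R(t).
\]
By Theorem \ref{teo:fsp}(2), we can fix an open ball $\Omega$ centred at the origin such that $\overline{B}_{r_*}$ and all the supports of $u(s)$ lie in one compact subset of $\Omega$. In this section, integrals and function norms are taken on $\Omega$, and $p$ and $\mu$ refer to $u$. Since $dt=\kappa^{-1}R^{1/\beta}ds$, \eqref{eq:weak} and \eqref{eq:sharp} become
\begin{align}
\frac{d}{ds}\int\psi u&=\frac1\kappa\cK(u;\psi)-\int u\,y\cdot\nabla\psi,\label{eq:weak2}\\
\frac{d}{ds}\int F(u)&\leq\frac1\kappa\Big(2\cK(u;P)+\int\mu\,\A P:\nabla^2P\Big)+d\int\mu,\label{eq:sharp2}
\end{align}
for every polynomial $\psi$ and every continuous curve $P(s)$ in $\cP_N$. The centre of mass of $u(s)$ is zero by \eqref{eq:weak2}.

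\subsection{Relative entropy bounds}
Let $G(P)=U(P)^m/m$. This is the Legendre transform of $F$ and a multiple of $P_+^{2\omega}$, and $G'=U$. Given a smooth function $P$ on $\overline\Omega$ and a density $u\in\cX$ with compact support in $\Omega$, we put $\bar u=U(P)$, $\zeta=p-P$, and
\begin{gather*}
h=F(u)-Pu+G(P)=\int_P^p\big(u-U(\xi)\big)d\xi,\qquad \Psi=\int_P^pU(\xi)(\xi-P)\,d\xi,\\
H=H(u|P)=\int h,\qquad I=I(u|P)=\int u|\nabla\zeta|^2.
\end{gather*}
Both $h$ and $\Psi$ are non-negative. Writing $\Psi=\frac{u^{2\alpha}}{2\alpha(m-1)}-P\mu+\int_0^PG(\xi)\,d\xi$, we see that $\Psi\in W^{1,1}(\Omega)$ and
\begin{equation}\label{eq:Psi}
\nabla\Psi=u\zeta\nabla\zeta+h\nabla P.
\end{equation}
We always assume that $P$ lies in a fixed small $C^1$ neighbourhood of $P_*$. In particular $P<0$ near $\partial\Omega$.

\begin{lemma}\label{lem:elem}
Assume $H\leq1$. Then
\begin{equation}\label{eq:ck}
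\|u-\bar u\|_{L^1}\leq C\sqrt H,\qquad \int u\zeta^2\leq C(H+I).
\end{equation}
Moreover, let $\Sigma$ be $\Omega$ or $\Omega\setminus\overline{B}_r$, and suppose that $|P|\leq\lambda$ on $\Sigma\cap(\{u>0\}\cup\{P>0\})$. Then, for every measurable $E\subset\Sigma$,
\begin{equation}\label{eq:strip}
\int_E(\Psi+u\zeta^2)\leq C\lambda\int_Eh+C_{\lambda,\Sigma}H^{\frac1d}(H+I),
\end{equation}
where $C$ depends only on $m$.
\end{lemma}

\begin{proof}
The radial derivative of $P$ stays away from zero near $\{P=0\}$, so $\int U'(P+\xi)\leq C$ for $|\xi|\leq\lambda_0$, with $\lambda_0>0$ fixed. For $|f|\leq1$ and $0<\delta\leq\lambda_0$, Fenchel's inequality gives
\[
\delta\int f(u-\bar u)\leq H+\int\big(G(P+\delta f)-G(P)-\delta fU(P)\big)\leq H+C\delta^2.
\]
The choice $\delta=\lambda_0\sqrt H$ proves the first bound in \eqref{eq:ck}. The second is \eqref{eq:strip} with $\Sigma=\Omega$.

To prove \eqref{eq:strip}, we first note that
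\[
\Psi+u\zeta^2\leq C(p+|P|)h.
\]
Indeed, both sides are continuous and have the same homogeneity in $(p,P)$, so we may take $p=1$. Then both sides vanish only at $P=1$, to second order. The right-hand side grows like $P^2$ as $P\to-\infty$ and like $P^{2\omega+1}$ as $P\to+\infty$, and the left-hand side grows no faster. This settles the set $\{p\leq4\lambda\}$.

On $\Sigma\cap\{p>4\lambda\}$ we have $\Psi+u\zeta^2\leq Cu^{2\alpha}\leq Cv^2$, where $v=(u^\alpha-U(2\lambda)^\alpha)_+$. On $\Sigma'=\Sigma\cap\{v>0\}$ we have $P\leq p/2$, so $h\geq cup$. Therefore
\[
|\Sigma'|\leq C_\lambda H,\qquad \int_\Sigma|\nabla v|^2\leq C\int_{\Sigma'}u\big(|\nabla\zeta|^2+1\big)\leq C_\lambda(I+H).
\]
Since $v$ vanishes near $\partial\Omega$, the H\"older and Sobolev inequalities give $\int_\Sigma v^2\leq C_\Sigma|\Sigma'|^{1/d}\int_\Sigma|\nabla v|^2$.
\end{proof}

The velocity associated with a pressure $P$, and the resulting rate of change of $P$, are
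\[
V_P=\kappa^{-1}\nabla\cB(P)-y,\qquad \cN(P)=-V_P\cdot\nabla P-(m-1)P\dv V_P.
\]
They satisfy $-\dv(\bar uV_P)=U'(P)\cN(P)$. Moreover $\A P_*=-\kappa\,\mathrm{Id}$ and $V_{P_*}=0$. The next computation is of the type used in \cite{LT}.

\begin{prop}\label{prop:rel}
There is $\e_1>0$ with the following property. Let $P(s)$ be an absolutely continuous curve in some $\cP_N$. On any interval where $\|P-P_*\|_{C^4}\leq\e_1$ and $H\leq1$, the rescaled solution satisfies
\begin{equation}\label{eq:rel}
\frac{dH}{ds}+\frac12I\leq H+\int\big(\cN(P)-\partial_sP\big)(u-\bar u).
\end{equation}
Furthermore,
\begin{equation}\label{eq:first}
H(u(s)|P_*)\leq Ce^{-2s}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:weak2} and \eqref{eq:sharp2},
\[
\frac{dH}{ds}\leq\frac1\kappa\Big(\cK(u;P)+\int\mu\,\A P:\nabla^2P\Big)+\int\big(d\,\mu+u\,y\cdot\nabla P\big)-\int\partial_sP\,(u-\bar u).
\]
The middle integral equals $-\int u\,y\cdot\nabla\zeta$. Integrating by parts and writing $p=P+\zeta$, we find
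\begin{align*}
\cK(u;P)+\int\mu\,\A P:\nabla^2P&=\int u\big(\A P\,\nabla p+(m-1)p\nabla\Delta P\big)\cdot\nabla\zeta\\
&=\int u\big(\A P\,\nabla\zeta+(m-1)\zeta\nabla\Delta P+\nabla\cB(P)\big)\cdot\nabla\zeta.
\end{align*}
Next, $\int uV_P\cdot\nabla\zeta=-\int(\mu\dv V_P+uV_P\cdot\nabla P)$, and the last integral vanishes when $u$ is replaced by $\bar u$. Since $\mu-\bar u^m/m=(m-1)(h+P(u-\bar u))$, we get
\[
\int uV_P\cdot\nabla\zeta=-(m-1)\int h\dv V_P+\int\cN(P)(u-\bar u).
\]
Altogether,
\begin{align*}
\frac{dH}{ds}\leq{}&\frac1\kappa\int u\big(\A P\,\nabla\zeta+(m-1)\zeta\nabla\Delta P\big)\cdot\nabla\zeta\\
&-(m-1)\int h\dv V_P+\int\big(\cN(P)-\partial_sP\big)(u-\bar u).
\end{align*}
By \eqref{eq:ck}, the first two terms are at most $-I+C\e_1(H+I)$, which proves \eqref{eq:rel}. For $P=P_*$ the last inequality reads $dH/ds\leq-I$, with no restriction on $H$. The entropy-entropy production inequality $2H(u|P_*)\leq I(u|P_*)$ of \cite{CT1,O} then gives \eqref{eq:first}, as in \cite{CT2,MMS}.
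\end{proof}

The constant $2$ in this inequality can be made arbitrarily large by matching moments.

\begin{prop}\label{prop:gap}
For every $\Theta>0$ there are $N_0\in\mathbb N$ and $\e>0$ such that $I(u|P)\geq\Theta H(u|P)$ whenever
\[
\|P-P_*\|_{C^1}\leq\e,\quad\supp u\subset B_{r_*+\e},\quad H\leq\e,\quad\int\psi(u-\bar u)=0\ \mbox{ for all }\psi\in\cP_{N_0}.
\]
\end{prop}

\begin{proof}
Otherwise there are $u_n$, $P_n$ satisfying the assumptions with $N_0=n$ and $\e=1/n$, and such that $I_n<\Theta H_n$.

\medskip
\noindent\emph{Step 1: The interior.}

Fix $r<r_*$ and let $v_n=u_n^\alpha-\bar u_n^\alpha$. For large $n$, $\bar u_n$ lies between two positive constants on $B_r$. Since $1<m<2\alpha$, on this ball
\begin{gather*}
\min\{v_n^2,1\}+(\sqrt{u_n}-\sqrt{\bar u_n})^2\leq C_rh_n,\qquad h_n\leq C_rv_n^2,\\
|u_n-\bar u_n-\alpha^{-1}\bar u_n^{1-\alpha}v_n|\leq C_rv_n^2.
\end{gather*}
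Moreover $\nabla v_n=\alpha\sqrt{u_n}\nabla\zeta_n+\alpha(\sqrt{u_n}-\sqrt{\bar u_n})\nabla P_n$, so $\int_{B_r}|\nabla v_n|^2\leq CH_n$. By Poincar\'e's inequality and the bound on $\min\{v_n^2,1\}$, the average of $v_n$ on $B_r$ is $O(\sqrt{H_n})$. Hence $v_n/\sqrt{H_n}$ is bounded in $H^1(B_r)$.

Let $v$ be the strong $L^2(B_r)$ limit of a subsequence. Along it,
\[
\frac{u_n-\bar u_n}{\sqrt{H_n}}\to\alpha^{-1}U(P_*)^{1-\alpha}v\quad\mbox{in }L^1(B_r).
\]
The left-hand side is bounded in $L^1(\Omega)$ by \eqref{eq:ck}, and it annihilates $\cP_n$. By the Weierstrass theorem it tends to zero weakly as a measure on $\overline\Omega$. Thus $v=0$, and
\begin{equation}\label{eq:interior}
\int_{B_r}h_n=o(H_n)\quad\mbox{for every }r<r_*.
\end{equation}

\medskip
\noindent\emph{Step 2: The free boundary.}

Fix $0<\ell<r_*/4$ and set $\Sigma=\Omega\setminus\overline{B}_{r_*-2\ell}$. For large $n$, \eqref{eq:strip} applies with $\lambda=3r_*\ell$, and its last term is $o(H_n)$. Let $0\leq\chi\leq1$ be smooth, with $\chi=0$ on $B_{r_*-2\ell}$ and $\chi=1$ outside $B_{r_*-\ell}$. We test \eqref{eq:Psi} with $-y\chi$, noting that $\Psi_n$ vanishes near $\partial\Omega$. Since $-y\cdot\nabla P_n\geq r_*^2/8$ on $\Sigma$,
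\[
\frac{r_*^2}{8}\int\chi h_n\leq d\int_\Sigma\Psi_n+C_\ell\int_{\Sigma\cap B_{r_*-\ell}}\Psi_n+C\Big(\int_\Sigma u_n\zeta_n^2\Big)^{\frac12}I_n^{\frac12}.
\]
The middle term is $o(H_n)$ by \eqref{eq:strip} and \eqref{eq:interior}. Using these two estimates once more, we obtain
\[
H_n\leq\int_{B_{r_*-\ell}}h_n+\int\chi h_n\leq C\big(\ell+\sqrt{\Theta\ell}\big)H_n+o(H_n),
\]
with $C$ independent of $\ell$. As $H_n>0$, this is a contradiction for small $\ell$.
\end{proof}

\subsection{Convergence lemmas}
We first pass from the relative entropy to the support. Let $\Lambda=2d+6\omega+1$.

\begin{lemma}\label{lem:supp}
Let $\gamma>0$. Suppose that for all large $s$ there is $P(s)$ with
\[
\|P(s)-P_*\|_{L^\infty}\leq Ce^{-\gamma s},\qquad H(u(s)|P(s))\leq Ce^{-\Lambda\gamma s}.
\]
Then $\dist_H(\supp u(s),\overline{B}_{r_*})\leq C'e^{-\gamma s}$ for all $s\geq0$.
\end{lemma}

\begin{proof}
It suffices to consider large $s$. Let $\eta=\eta(s)=Ke^{-\gamma s}$, with $K$ such that $|P-P_*|\leq r_*\eta$. On $B_{r_*-3\eta}$ we have $P\geq r_*\eta$. If $u(s)$ vanished on a ball of radius $\eta$ contained in it, we would have $H\geq c\eta^{d+2\omega}$, contradicting $H\leq C\eta^\Lambda$. So every point of $\overline{B}_{r_*}$ lies within $5\eta$ of $\supp u(s)$.

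It remains to bound $\varrho(s)=\max\{|y|:y\in\supp u(s)\}$. Let $T=c_1\eta^2$ and $\delta=r_*\kappa T/4$, with $c_1>0$ to be chosen, and let $|y_0|\geq\max\{\varrho(s)+\delta,r_*+2\eta\}$. By Young's inequality,
\[
u^m\leq C(h+P_+^{2\omega}),\qquad\mbox{and}\qquad P_+\leq2r_*(r_*+\eta-|y|)_+.
\]
Thus, on $B_r(y_0)$, $u$ vanishes if $r\leq\delta$, $P_+$ vanishes if $r\leq\eta$, and $P_+\leq2r_*r$ in any case. Consequently
\[
\sup_{r>0}\Big(\frac T{r^4}\Big)^\omega r^{-d}\int_{B_r(y_0)}u^m\leq CT^\omega\delta^{-d-4\omega}H+C\Big(\frac T{\eta^2}\Big)^\omega\leq C_{c_1}\eta+Cc_1^\omega.
\]
This is at most $\e_0$ if $c_1$ is small and $s$ is large.

Let $t$ correspond to $s$, and $R=R(t)$. The function $(t',y)\mapsto R^d\rho(t+R^{1/\beta}t',Ry)$ equals $u(s)$ at $t'=0$ and satisfies \eqref{eq:local} with the same constants. By the proof of Theorem \ref{teo:fsp}(1), for $t'\leq T$ it vanishes at almost every such $y_0$. The time $t'=T$ corresponds to $s+\Delta$, where $\Delta=\Delta(s)=\beta\ln(1+\kappa T/\beta)=\kappa T(1+o(1))$. Hence
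\begin{equation}\label{eq:retreat}
\varrho(s')\leq e^{s-s'}\max\{\varrho(s)+\delta,\,r_*+2\eta(s)\}\quad\mbox{for }s\leq s'\leq s+\Delta.
\end{equation}
If the maximum is the first entry, then $\varrho(s+\Delta)\leq\varrho(s)+\delta-r_*(1-e^{-\Delta})\leq\varrho(s)-r_*\Delta/2$. Also $\eta(s)-\eta(s+\Delta)\leq\gamma\eta(s)\Delta$. So the excess $X=\varrho-r_*-3\eta$ satisfies, in both cases,
\[
X(s+\Delta)\leq\max\{X(s)-r_*\Delta/4,\,0\}.
\]
The sequence $s_{k+1}=s_k+\Delta(s_k)$ diverges because $\Delta$ is positive and continuous. Therefore $X(s_k)\leq0$ for large $k$, and \eqref{eq:retreat} gives $\varrho\leq r_*+4\eta(s_k)$ on $[s_k,s_{k+1}]$.
\end{proof}

By \eqref{eq:first}, the lemma applies with $P=P_*$ and $\gamma=2/\Lambda$. In particular
\begin{equation}\label{eq:rough}
\dist_H(\supp u(s),\overline{B}_{r_*})\to0\quad\mbox{as }s\to\infty.
\end{equation}

We now construct the polynomial pressures. For $N\geq2$, consider $\Gamma(P)=\int G(P)$ on a neighbourhood of $P_*$ in $\cP_N$. The set $\{P>0\}\cap\Omega$ has the form $\{\xi\,r_P(e)e:0\leq\xi<1,\ |e|=1\}$. In these coordinates, $P$ is $1-\xi$ times a positive smooth function of $(P,\xi,e)$. Hence $\Gamma$ is smooth, and
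\[
D\Gamma(P)\psi=\int U(P)\psi,\qquad D^2\Gamma(P)(\psi,\psi)=\int U'(P)\psi^2.
\]
We equip polynomials with the Hilbert norm $\|\psi\|_*^2=\int U'(P_*)\psi^2$. By \eqref{eq:first} and \eqref{eq:ck}, the moments of $u(s)$ converge to those of $U(P_*)$. The inverse function theorem and \eqref{eq:weak2} then provide, for large $s$, an absolutely continuous curve $P_N(s)\to P_*$ in $\cP_N$ such that
\begin{equation}\label{eq:match}
\int\psi\big(u(s)-U(P_N(s))\big)=0\quad\mbox{for all }\psi\in\cP_N.
\end{equation}
Write $H_N=H(u|P_N)$ and $I_N=I(u|P_N)$. For $P\in\cP_N$ near $P_*$, \eqref{eq:match} gives
\[
H(u|P)-H_N=\Gamma(P)-\Gamma(P_N)-D\Gamma(P_N)(P-P_N)\geq c\|P-P_N\|_*^2.
\]
Taking $P=P_*$, and then $P=P_j$ with $2\leq j\leq N$, we obtain for large $s$
\begin{equation}\label{eq:pyth}
H_N+\|P_N-P_*\|_*^2\leq Ce^{-2s},\qquad \|P_N-P_j\|_*^2\leq CH_j.
\end{equation}
From here on, the constants and the meaning of ``large $s$'' may depend on $N$.

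The map $\cN$ is polynomial and sends $\cP_j$ into $\cP_{3j}$. To compute its differential $L$ at $P_*$, let
\[
\cL\psi=-(m-1)P_*\Delta\psi+y\cdot\nabla\psi.
\]
Then $D\cB(P_*)=-(\cL+\kappa-1)$, and, since $V_{P_*}=0$,
\begin{equation}\label{eq:L}
L=\kappa^{-1}\cL\,D\cB(P_*)=-\kappa^{-1}\cL(\cL+\kappa-1).
\end{equation}
This is the factorization found in \cite{MS}. In particular $L$ preserves each $\cP_N$.

\begin{lemma}\label{lem:fast}
For every integer $n\geq2$ there is $N$ such that, for large $s$,
\[
H_N(s)+\int_s^\infty I_N\,ds'\leq Ce^{-2ns}.
\]
\end{lemma}

\begin{proof}
Assume that $H_j\leq Ce^{-2ns}$ for some $j\geq2$ and $n\geq1$. By \eqref{eq:pyth}, this holds for $n=1$. We prove the assertion for $n+1$. Let $\Theta=8n+20$ and $N=\max\{3j,N_0\}$, with $N_0$ given by Proposition \ref{prop:gap}. By \eqref{eq:rough}, \eqref{eq:match} and \eqref{eq:pyth}, we have $I_N\geq\Theta H_N$ for large $s$. By \eqref{eq:pyth} again,
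\[
\big\|\cN(P_N)-\cN(P_j)-L(P_N-P_j)\big\|_{L^\infty}\leq Ce^{-s}\|P_N-P_j\|_*\leq Ce^{-(n+1)s}.
\]
The polynomials $\cN(P_j)$, $L(P_N-P_j)$ and $\partial_sP_N$ belong to $\cP_N$. Hence, by \eqref{eq:match} and \eqref{eq:ck}, the integral in \eqref{eq:rel} with $P=P_N$ is at most
\[
Ce^{-(n+1)s}\sqrt{H_N}\leq H_N+Ce^{-2(n+1)s}.
\]
It follows that
\[
\frac{dH_N}{ds}+(2n+3)H_N+\frac14I_N\leq Ce^{-2(n+1)s},
\]
and we conclude by Gr\"onwall's lemma and an integration over $(s,\infty)$.
\end{proof}

\subsection{Proof of the second main theorem}

\begin{proof}[Proof of Theorem \ref{teo:shape}]\mbox{}

\medskip
\noindent\emph{Step 1: The spectrum.}

On $B_{r_*}$ we have $U'(P_*)\cL\psi=-\dv(U(P_*)\nabla\psi)$, so $\cL$ is symmetric for $\|\cdot\|_*$. Let $Y_\ell$ be a homogeneous harmonic polynomial of degree $\ell$, where $\ell\leq1$ if $d=1$. Up to terms of lower degree, $\cL$ multiplies $|y|^{2k}Y_\ell$ by
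\[
\lambda_{\ell k}=\ell+2k+(m-1)k(2k+2\ell+d-2).
\]
These are therefore its eigenvalues on polynomials. The eigenvalues $0$ and $1$ correspond to $\cP_1$. The next one is $\lambda=2$ if $d\geq2$, and $\lambda=m+1$ if $d=1$. In both cases $\lambda(\lambda+\kappa-1)/\kappa=\nu$. Let $\Pi$ be the orthogonal projection onto the complement of $\cP_1$ in $\cP_N$. By \eqref{eq:L}, $\Pi$ commutes with $L$, and $L\leq-\nu$ on its range.

\medskip
\noindent\emph{Step 2: Decay of the pressure.}

Fix an integer $n>\Lambda\nu/2$ and let $N$ be given by Lemma \ref{lem:fast}. Set $P=P_N$, $Q=P-P_*$ and $J=H_N+I_N$. Let $\psi\in\cP_N$ with $\|\psi\|_*=1$. Substituting $p=P+\zeta$ in
\[
\cK(u;\psi)=\int u\nabla p\cdot\big(\A\psi\,\nabla p+(m-1)p\nabla\Delta\psi\big)
\]
and using \eqref{eq:ck}, we get $|\cK(u;\psi)-\cK(\bar u;\psi)|\leq C(\sqrt J+J)$. We now apply \eqref{eq:bohm} on $\{P>0\}$. There are no boundary terms, because $\bar u$ vanishes on the boundary of this set. Thus
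\[
\frac1\kappa\cK(\bar u;\psi)-\int\bar u\,y\cdot\nabla\psi=\int\bar uV_P\cdot\nabla\psi=\int\psi\,U'(P)\cN(P).
\]
Differentiating \eqref{eq:match} and using \eqref{eq:weak2}, we find
\[
\Big|\int\psi\,U'(P)\big(\partial_sP-\cN(P)\big)\Big|\leq C(\sqrt J+J).
\]
Since $\cN(P)=LQ+O(\|Q\|_*^2)$ and $\partial_sQ-LQ\in\cP_N$, it follows that
\[
\|\partial_sQ-LQ\|_*\leq C\big(\|Q\|_*^2+\sqrt J+J\big).
\]
The densities $U(P)$ and $U(P_*)$ have the same mass and centre of mass. Taylor's formula for $D\Gamma$ then gives $\|Q-\Pi Q\|_*\leq C\|Q\|_*^2$, so $\|Q\|_*\leq2\|\Pi Q\|_*$ for large $s$. Hence
\begin{equation}\label{eq:ode}
\frac{d}{ds}\|\Pi Q\|_*\leq\big(-\nu+C\|Q\|_*\big)\|\Pi Q\|_*+C(\sqrt J+J).
\end{equation}
By \eqref{eq:pyth}, $\|Q\|_*\leq Ce^{-s}$. Since $n>\nu$, Lemma \ref{lem:fast} shows that $e^{\nu s}(\sqrt J+J)$ is integrable at infinity. Therefore $\|Q\|_*\leq Ce^{-\nu s}$. As $H_N\leq Ce^{-\Lambda\nu s}$, Lemma \ref{lem:supp} applies with $\gamma=\nu$. Multiplying by $R(t)=e^s$, we obtain \eqref{eq:shape}.

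\medskip
\noindent\emph{Step 3: Optimality.}

We use the ellipsoidal solutions of \cite{DM}. The equation $\partial_sP=\cN(P)$ preserves the polynomials $P=b_0-\frac12\sum_{i=1}^db_iy_i^2$ and conserves $\int U(P)$. Take such a $P(0)$ close to $P_*$, with unit mass. The argument leading to \eqref{eq:ode}, now with $J=0$, shows that $P(s)$ stays close to $P_*$ and converges to it exponentially. Let $\rho$ be any gradient flow solution with $\rho_0=U(P(0))$. Then $H(u(0)|P(0))=0$, and \eqref{eq:rel} forces $u(s)=U(P(s))$ for all $s$.

If $d=1$, we choose a small time shift $t_0>0$ of the Barenblatt solution. The distance in \eqref{eq:shape} is then $r_*(R(t+t_0)-R(t))\geq cR(t)^{1-1/\beta}$.

If $d\geq2$, we choose $b_1(0)\neq b_2(0)$. The support of $u(s)$ is an ellipsoid with semi-axes $a_i=\sqrt{2b_0/b_i}$, transported by $V_P$. With $b=\sum_{i=1}^db_i$, we have $(V_P)_i=\kappa^{-1}b_i(b_i+(m-1)b)y_i-y_i$, and so
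\[
\frac{d}{ds}\ln\frac{a_1}{a_2}=\frac{b_1-b_2}{\kappa}\big(b_1+b_2+(m-1)b\big)=\big(-\nu+O(\|P-P_*\|_*)\big)\ln\frac{a_1}{a_2}.
\]
Thus $|a_1-a_2|\geq ce^{-\nu s}$, and the distance in \eqref{eq:shape} is at least $cR(t)^{1-\nu}$.
\end{proof}

\appendix
\section{A weighted transport inequality}

For $a\equiv1$, the following lemma is the above-tangent form of McCann's displacement convexity \cite{Mc}.

\begin{lemma}\label{lem:tangent}
Let $\rho,\tilde\rho\in\cX$, let $\bt$ be the optimal map from $\rho$ to $\tilde\rho$ and $\tilde\bt$ its inverse, and let $a$ be a weight. Then
\[
\int\rho\nabla(ap)\cdot(\bt-x)\leq\int(a\circ\tilde\bt)F(\tilde\rho)-\int aF(\rho)+\int F(\rho)\nabla a\cdot(\bt-x).
\]
\end{lemma}

\begin{proof}
Let $f=a\mu$, so that $\rho\nabla(ap)=\nabla f+F(\rho)\nabla a$. Since $|\nabla f|\leq C\sqrt\rho\,(|g|+\rho^\alpha)$, we have $f\in W^{1,1}(\R^d)$ and $|\nabla f|(|x|+|\bt|)\in L^1$.

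Write $\bt=\nabla\varphi$ with $\varphi$ convex, and let $D\bt$ be the pointwise Hessian of $\varphi$. Let $\varphi_k$ be the largest $k$-Lipschitz function below $\varphi$. It is convex, and mollification and Fatou's lemma give $\int f\Delta\varphi_k\leq-\int\nabla f\cdot\nabla\varphi_k$ for its pointwise Laplacian. In the interior of the domain of $\varphi$, we have $|\nabla\varphi_k|\leq|\bt|$ a.e., and $\varphi_k=\varphi$ locally for large $k$. Outside this set, $f$ and $\nabla f$ vanish a.e. Letting $k\to\infty$, we get
\[
\int\nabla f\cdot(\bt-x)\leq-\int a\mu\,(\operatorname{tr}D\bt-d).
\]
By \cite[Theorem 4.4]{Mc}, $\rho=\tilde\rho(\bt)\det D\bt$ holds $\rho$-a.e. Since $D\bt$ is symmetric and positive definite there,
\[
-(m-1)(\operatorname{tr}D\bt-d)\leq-(m-1)\ln\det D\bt\leq(\det D\bt)^{1-m}-1.
\]
Recalling that $\mu=(m-1)F(\rho)$, we conclude that
\[
\int\nabla f\cdot(\bt-x)\leq\int\frac{a\rho\,\tilde\rho(\bt)^{m-1}}{m(m-1)}-\int aF(\rho)=\int(a\circ\tilde\bt)F(\tilde\rho)-\int aF(\rho).\qedhere
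\]
\end{proof}

\end{document}
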